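\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\ddb{i\partial\bar\partial}
\newcommand\V{{\mathcal V}}
\newcommand\Q{{\mathcal Q}}

\title[Stability and singularities of the anomaly flow]{On the stability and the singularities of the anomaly flow on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the anomaly flow on a K\"ahler Calabi-Yau manifold can become singular in finite time even if the initial balanced class is the $(n-1)$-th power of a K\"ahler class. This answers a question of Phong, Picard and Zhang in the negative in every dimension $n\geq3$. We also show that the flow converges when the initial form is $C^0$-close to the $(n-1)$-th power of any K\"ahler metric, whereas $L^1$-closeness is not enough.
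\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact complex manifold of dimension $n\geq 3$ with a complex volume form $\Omega$, that is, an $(n,0)$-form without zeros. The anomaly flow with zero slope parameter, also called the Type IIB flow, is the equation
\begin{equation}\label{AF}
\tfrac{\partial}{\partial t}(|\Omega|_{\omega}\omega^{n-1})=\ddb\omega^{n-2}\,,\quad \omega(0)=\omega_0
\end{equation}
for Hermitian metrics, introduced in \cite{PPZ}. It preserves the conformally balanced condition $d(|\Omega|_\omega\omega^{n-1})=0$ and the class of $|\Omega|_\omega\omega^{n-1}$. A unique short-time solution exists by \cite{PPZ} in the conformally balanced case and by \cite{BV} in general. Extension criteria and compactness theorems can be found in \cite{FPPZ,GV,Kl}, and finite-time singularities are known on some non-K\"ahler manifolds (see the survey \cite{Pi}). On K\"ahler manifolds there are two convergence results.

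\begin{theorem}[Phong, Picard and Zhang {\cite[Theorem 2]{PPZ}}; Bedulli and Vezzoni {\cite[Theorem 1.2]{BV}}]\label{known}
Let $\chi$ be a K\"ahler metric on $M$.
\begin{enumerate}[(i)]
\item If $\Omega$ is holomorphic and $|\Omega|_{\omega_0}\omega_0^{n-1}=\chi^{n-1}$, then \eqref{AF} exists for all time and $|\Omega|_\omega\omega^{n-1}$ converges smoothly to $\chi_\infty^{n-1}$, where $\chi_\infty\in[\chi]$ is Ricci-flat.
\item If $|\Omega|_\chi$ is constant, there is $\delta>0$ such that \eqref{AF} exists for all time and converges smoothly whenever $\||\Omega|_{\omega_0}\omega_0^{n-1}-\chi^{n-1}\|_{C^k}<\delta$ for all $k\in\mathbb N$.
\end{enumerate}
\end{theorem}

Part (ii) was motivated by the following problem of \cite{PPZ} (see \cite[Section 1]{BV}): {\em does the flow converge for every conformally balanced $\omega_0$ such that $[|\Omega|_{\omega_0}\omega_0^{n-1}]=[\chi^{n-1}]$?} Our first result enlarges the set of admissible data in both parts of Theorem \ref{known}. For conformally balanced metrics it involves no derivatives at all.

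\begin{theorem}\label{stab}
Let $\chi$ be a K\"ahler metric on $M$, let $p>2n$ and $\epsilon>0$. There is $\delta>0$ with the following property. Let $\omega_0$ be a Hermitian metric such that
$$
\||\Omega|_{\omega_0}\omega_0^{n-1}-\chi^{n-1}\|_{C^0}+\|d(|\Omega|_{\omega_0}\omega_0^{n-1})\|_{L^p}<\delta\,,
$$
and assume that one of the following holds:
\begin{enumerate}[(a)]
\item $|\Omega|_\chi$ is constant;
\item $\Omega$ is holomorphic and $\omega_0$ is conformally balanced.
\end{enumerate}
Then \eqref{AF} exists for all time and converges, exponentially fast in every $C^k$, to an astheno-K\"ahler metric $\omega_\infty$. In case {\rm(a)} we have $\||\Omega|_{\omega}\omega^{n-1}-\chi^{n-1}\|_{C^0}<\epsilon$ for all $t$. In case {\rm(b)} $\omega_\infty$ is K\"ahler and Ricci-flat.
\end{theorem}

Our main result is that the smallness assumption cannot be removed, nor weakened to smallness in $L^1$.

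\begin{theorem}\label{main}
Let $(M,\chi)$ be a compact K\"ahler threefold with a holomorphic volume form $\Omega$, and let $\Sigma\subset M$ be a smooth rational curve with normal bundle $\mathcal O(-1)^{\oplus2}$. For every integer $k\geq2$ and every $\delta>0$ there is a smooth conformally balanced metric $\omega_0$ with
$$
[|\Omega|_{\omega_0}\omega_0^2]=[\chi^2]\,,\qquad \||\Omega|_{\omega_0}\omega_0^2-\chi^2\|_{L^1}<\delta\,,
$$
for which the maximal existence time $T$ of \eqref{AF} is finite. As $t\to T$, the function $|\Omega|_{\omega(t)}$ stays between two positive constants, $\omega(t)$ converges smoothly to a Hermitian metric on $M\setminus\Sigma$, and
$$
C^{-1}(T-t)^k\leq\int_\Sigma\omega(t)\leq C(T-t)^k\,.
$$
\end{theorem}

The theorem applies, for instance, to the lines on a general quintic threefold \cite{Ka}.

\begin{cor}\label{alln}
In every dimension $n\geq3$ there are a compact Ricci-flat K\"ahler manifold $(M,\chi)$ with a holomorphic volume form and conformally balanced metrics $\omega_0$ for which \eqref{AF} is singular in finite time, although $|\Omega|_{\omega_0}\omega_0^{n-1}$ is cohomologous and arbitrarily $L^1$-close to $\chi^{n-1}$.
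\end{cor}

Hence the existence time is not determined by the initial class. This is in contrast with the pluriclosed flow on K\"ahler manifolds \cite{Str}. For nonzero slope parameter, a dependence on the representative was found in \cite{FHP} on non-K\"ahler threefolds. We do not know whether singularities occur on complex tori, nor whether smallness in $L^q$ for some $1<q<\infty$ implies convergence.

\smallskip
The idea behind Theorem \ref{main} is that a balanced class does not fix the area of a curve. Near $\Sigma$ our solution stays close to the Ricci-flat metrics of Candelas and de la Ossa \cite{CO}, and the area of $\Sigma$ is driven to zero by a non-K\"ahler polynomial solution of the linearized flow on their asymptotic cone. This gives an approximate solution in the class $[\chi^2]$. To correct it we invert the linearized flow, using a logarithmic Hardy inequality and an abstract result which removes the growing modes. That result is stated in section \ref{abstract} and proved in section \ref{last}.

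Producing singularities from a mode of a stationary cone goes back to Vel\'azquez \cite{Ve}; for the Ricci flow, and for the transplantation of singularities to closed manifolds, see Stolarski \cite{St1,St2}. Balanced metrics which are conical near $\Sigma$ were first built by Fu, Li and Yau \cite{FLY}, and invariant stationary solutions on the conifold are studied in \cite{FG}. The proof of Theorem \ref{stab} adapts arguments of Simon \cite{Si} and of Koch and Lamm \cite{KL} for the Ricci-DeTurck flow.

\bigskip
\noindent{\em Notation.} On a K\"ahler manifold, $\square=\frac12(dd^*+d^*d)$ and $\Lambda$ is the contraction with the K\"ahler form. We normalize $dd^c=\ddb$. A contraction of two tensors is denoted by $*$. The positive constants $c,C$ may change from line to line.

\section{A solvability result for recursions with finitely many growing modes}\label{abstract}

Let $\V$ be a real vector space with a sequence of norms $\|\cdot\|_j$. Let $S_j\colon\V\to\V$ and $p_j\colon\V\to\R^d$ be linear maps, and let $N$ be a $d\times d$ matrix with $|Nz|\geq2|z|$ for all $z$. The following is a variant of the Lyapunov-Perron method.

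\begin{theorem}\label{rec}
Assume that there are $K\geq1$ and $\varepsilon_j\to0$ such that, for all large $j$ and all $v\in\V$,
\begin{enumerate}[(i)]
\item $|p_jv|\leq K\|v\|_j$;
\item $|p_{j+1}S_jv-Np_jv|\leq\varepsilon_j\|v\|_j$;
\item $\|S_jv\|_{j+1}\leq\frac12\|v\|_j+K|p_jv|$.
\end{enumerate}
Then there are $j_0$, $C$ and a linear map which assigns to every sequence $(f_j)_{j\geq j_0}$ with $\sup\|f_j\|_{j+1}<\infty$ a sequence $(v_j)_{j\geq j_0}$ satisfying
$$
v_{j+1}=S_jv_j+f_j\,,\qquad \sup\|v_j\|_j\leq C\sup\|f_j\|_{j+1}\,.
$$
\end{theorem}

\begin{rem}{\em The maps $p_j$ need not be onto. We will take for $\V$ the space of exact forms, so the cohomology class is preserved without our having to decide which modes of the cone come from exact forms on $M$.}
\end{rem}

\section{Proof of Theorem \ref{stab}}

The volume form $\mu=|\Omega|^2_\omega\,\omega^n/n!$ does not depend on $\omega$. We identify a real $(n-1,n-1)$-form $u$ with the Hermitian tensor given by $u\wedge i\,dz^a\wedge d\bar z^b=u^{a\bar b}\mu$, and we define the $(n-2,n-2)$-form $\Psi(u)$ by
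$$
\Psi(u)\wedge i\,dz^c\wedge d\bar z^d\wedge i\,dz^a\wedge d\bar z^b=(u^{c\bar d}u^{a\bar b}-u^{a\bar d}u^{c\bar b})\,\mu\,.
$$
Put $E(u)=\ddb\Psi(u)$. Both $\Psi$ and $E$ are quadratic, and $\Psi(u,v)$, $E(u,v)$ denote the associated symmetric bilinear maps.

\begin{lemma}\label{quad}
After dividing $t$ by $n-1$, the flow \eqref{AF} is equivalent to
\begin{equation}\label{flow}
\partial_tu=E(u)
\end{equation}
for the positive form $u=|\Omega|_\omega\omega^{n-1}/(n-1)!$. If $\chi$ is a K\"ahler metric with volume form $\mu$ and $\bar u=\chi^{n-1}/(n-1)!$, then $E(\bar u)=0$ and
\begin{equation}\label{lin}
2E(\bar u,v)=-\square v\quad\mbox{for every closed }v\,.
\end{equation}
\end{lemma}

\begin{proof}
As in \cite{FP}, let $\eta=|\Omega|_\omega\omega$. Then $|\Omega|_\omega\omega^{n-1}=|\Omega|_\eta^2\eta^{n-1}$ and $\omega^{n-2}=|\Omega|^2_\eta\eta^{n-2}$. Hence $(u^{a\bar b})$ is the inverse of $\eta$ and $\Psi(u)=\omega^{n-2}/(n-2)!$. This gives \eqref{flow} and $E(\bar u)=0$. Diagonalizing $v$ we find $2\Psi(\bar u,v)=\Lambda v$, and the K\"ahler identities give $\ddb\Lambda v=-\partial\partial^*v=-\square v$ for closed $v$ (cf. \cite[Lemma 3.3]{BV}).
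\end{proof}

If $m$ is the density of $\mu$ in local coordinates, then
\begin{equation}\label{local}
E(u)^{a\bar b}=m^{-1}\partial_c\partial_{\bar d}\big(m(u^{c\bar d}u^{a\bar b}-u^{a\bar d}u^{c\bar b})\big)\,,
\end{equation}
and $du$ is given by the divergences $\partial_a(mu^{a\bar b})$ and their conjugates. Fix a background Chern connection $\nabla$ and let $\Delta_u=\frac12u^{c\bar d}(\nabla_c\nabla_{\bar d}+\nabla_{\bar d}\nabla_c)$. Apart from $\Delta_uu$, every second order term in \eqref{local} contains the derivative of a divergence. Since $du$ is constant in time, a solution of \eqref{flow} satisfies the strongly parabolic system
\begin{equation}\label{par}
\partial_tu=\Delta_uu+\nabla u*\nabla u+{\rm l.o.t.}\,,
\end{equation}
where the lower order terms are polynomial in $u$ and affine in $\nabla u$, with smooth coefficients depending on $du(0)$. In the same way, for closed $u$ and $v$ the principal part of $v\mapsto2E(u,v)$ is $\Delta_uv$.

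\begin{lemma}\label{bern}
Let $\bar u(t)$ be a uniformly positive family of forms with bounded derivatives of all orders. There is $\epsilon_0>0$ such that every smooth solution of \eqref{flow} on $[0,T)$, $T\leq\infty$, with $|u-\bar u|\leq\epsilon_0$ has bounded derivatives of all orders. In particular it extends past $T$ if $T<\infty$. If moreover $u$ and $\bar u$ are both closed solutions, then $\|(u-\bar u)(t)\|_{C^0}\leq e^{Ct}\|(u-\bar u)(0)\|_{C^0}$, with $C$ independent of $u$.
\end{lemma}

\begin{proof}
Let $v=u-\bar u$. For small $\epsilon_0$, \eqref{par} gives
\begin{align*}
(\partial_t-\Delta_u)|v|^2&\leq-c|\nabla v|^2+C'\,,\\
(\partial_t-\Delta_u)|\nabla v|^2&\leq-c|\nabla^2v|^2+C|\nabla v|^4+C'\,,
\end{align*}
where only $C'$ depends on $du(0)$. In the evolution of $F=(\epsilon_0+|v|^2)|\nabla v|^2$ the cross term is at most $C\epsilon_0|\nabla v|^2|\nabla^2v|\leq c\epsilon_0|\nabla^2v|^2+C\epsilon_0|\nabla v|^4$. Thus $(\partial_t-\Delta_u)F\leq-\frac c2|\nabla v|^4+C'$ for small $\epsilon_0$, and the maximum principle bounds $\nabla v$. The $L^p$ and Schauder estimates for \eqref{par} then bound all derivatives.

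If $u,\bar u$ are closed solutions, then $|(\partial_t-\Delta_u)v|\leq C(|\nabla v|^2+|\nabla v|+|v|)$. Hence $(\partial_t-\Delta_u)|v|^2\leq C|v|^2$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{stab}$]
We begin with case (a). Multiplying $\mu$ by a constant only rescales time in \eqref{flow}, so we may assume $\mu=\chi^n/n!$. Let $\bar u=\chi^{n-1}/(n-1)!$ and $v_0=u(0)-\bar u$. With $G$ the Green operator of $\square$ and $H$ the harmonic projection, write $v_0=w_0+z$, where
$$
w_0=\partial\partial^*G\,\bar\partial\bar\partial^*Gv_0\,,\qquad z=Hv_0+\partial^*G\partial v_0+\partial\partial^*G\,\bar\partial^*G\bar\partial v_0\,.
$$
The form $w_0$ is real and exact. Put $\alpha=1-2n/p$. Elliptic $L^p$ estimates and the Sobolev embedding give $\|z\|_{C^\alpha}\leq C\delta$, hence $\|w_0\|_{C^0}\leq C\delta$. The form $w=u-\bar u-z$ stays exact, so by \eqref{lin}
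$$
w=e^{-t\square}w_0+\mathcal K\big(\Lambda z+\Psi(z+w)\big)\,,\qquad \mathcal KF(t):=\int_0^te^{-(t-s)\square}\,\ddb F(s)\,ds\,.
$$

The usual heat kernel bounds and the spectral gap on exact forms give $\gamma>0$ with
$$
\|\square^je^{-t\square}\ddb F\|_{C^0}\leq Ce^{-2\gamma t}\,t^{-1-j+\alpha/2}\|F\|_{C^\alpha}\,,\quad j=0,1\,.
$$
Moreover $\|w\|_{C^\alpha}$ is equivalent to $\|w\|_{C^0}+\sup_{0<r\leq1}r^{1-\alpha/2}\|\square e^{-r\square}w\|_{C^0}$ (see \cite{Lu}). Put $\bar t=\min(t,1)$. Splitting the integrals at $s=t/2$ we see that
\begin{gather*}
\int_0^te^{-2\gamma(t-s)}(t-s)^{-1+\alpha/2}\,\bar s^{-\alpha/2}ds\leq C\,,\\
r^{1-\alpha/2}\int_0^te^{-2\gamma(t-s)}(r+t-s)^{-2+\alpha/2}\,\bar s^{-\alpha/2}ds\leq C\bar t^{-\alpha/2}\,.
\end{gather*}
Therefore
\begin{equation}\label{maxreg}
\|\mathcal KF(t)\|_{C^0}+\bar t^{\alpha/2}\|\mathcal KF(t)\|_{C^\alpha}\leq C\sup_{s\leq t}\bar s^{\alpha/2}\|F(s)\|_{C^\alpha}\,.
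\end{equation}
The same computation gives
\begin{equation}\label{maxreg2}
e^{\gamma t}\|\mathcal KF(t)\|_{C^\alpha}\leq C\sup_{s\leq t}e^{\gamma s}\|F(s)\|_{C^\alpha}\,.
\end{equation}

Let $X(t)=\sup_{s\leq t}(\|w(s)\|_{C^0}+\bar s^{\alpha/2}\|w(s)\|_{C^\alpha})$. This function is continuous and $X(0)\leq C\delta$. Since $\|\Psi(v)\|_{C^\alpha}\leq C\|v\|_{C^0}\|v\|_{C^\alpha}$, \eqref{maxreg} yields $X\leq C\delta+C(\delta+X)^2$. For small $\delta$ it follows that $X\leq2C\delta$ as long as the flow exists. By Lemma \ref{bern} it exists for all time, with bounded derivatives.

For $t\geq1$ the exact form $\dot w=\partial_tw$ solves $(\partial_t+\square)\dot w=2\ddb\Psi(z+w,\dot w)$, and $\|z+w\|_{C^\alpha}\leq C\delta$. Hence \eqref{maxreg2}, started at $t=1$, gives $\|\dot w\|_{C^\alpha}\leq Ce^{-\gamma t}$. By interpolation $u$ converges exponentially fast in every $C^k$ to a positive zero of $E$, and so $\partial\bar\partial\omega_\infty^{n-2}=0$.

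\medskip
In case (b) let $\bar u(t)$ be the solution given by Theorem \ref{known}(i). The function $|\Omega|_{\chi_\infty}$ is constant, so case (a) provides a $C^0$-neighbourhood of $\chi_\infty^{n-1}/(n-1)!$ from which all closed solutions converge. The solution $\bar u$ enters it at some time $T_1$. By Lemma \ref{bern}, for small $\delta$ the solution $u$ exists on $[0,T_1]$ and $u(T_1)$ lies in the same neighbourhood. The limit is conformally balanced and astheno-K\"ahler, hence K\"ahler and Ricci-flat by \cite[Lemma 1]{PPZ}.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first describe the local model. Let $Y$ be the total space of $\mathcal O(-1)^{\oplus2}$ over $\Sigma=\mathbb P^1$, with the usual coordinates $(z,w_1,w_2)$. Put $\rho=(1+|z|^2)(|w_1|^2+|w_2|^2)$ and $s=\log\rho$, and denote $d/ds$ by a prime. On $Y\setminus\Sigma$ the forms
$$
\alpha_0=i\partial s\wedge\bar\partial s\,,\quad \alpha_1=\ddb\log(1+|z|^2)\,,\quad \alpha_2=\ddb\log(|w_1|^2+|w_2|^2)
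$$
have rank one and $\ddb s=\alpha_1+\alpha_2$. A suitable constant multiple $\Omega_Y$ of $dz\wedge dw_1\wedge dw_2$ has volume form $\mu=\rho^2\alpha_0\alpha_1\alpha_2$. Integrals of functions over $Y$ or $M$ are taken with respect to $\mu$.

For functions $m_1,m_2$ of $s$, with sum $m$, we set
$$
\Phi[m_1,m_2]=m\,\alpha_1\alpha_2+m_1'\,\alpha_0\alpha_2+m_2'\,\alpha_0\alpha_1=d\big(d^cs\wedge(m_1\alpha_2+m_2\alpha_1)\big)\,.
$$
This form is positive when $m,m_1',m_2'>0$. If $m_1/\rho^2$ and $m_2/\rho$ are smooth functions of $\rho$, then the primitive on the right is smooth across $\Sigma$, because $\rho^2d^cs\wedge\alpha_2=d^c\rho\wedge(\ddb\rho-\rho\alpha_1)$. We have
\begin{gather*}
\Psi(\Phi[m_1,m_2])=\rho^{-2}(m_1'm_2'\,\alpha_0+mm_2'\,\alpha_1+mm_1'\,\alpha_2)\,,\\
\ddb(f_0\alpha_0+f_1\alpha_1+f_2\alpha_2)=\Phi[f_2'-f_0,f_1'-f_0]
\end{gather*}
for any functions $f_i$ of $s$. Therefore
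\begin{equation}\label{red}
E(\Phi[m_1,m_2])=\Phi[e_1,e_2]\,,\qquad e_i=(\rho^{-2}mm_i')'-\rho^{-2}m_1'm_2'\,.
\end{equation}

For $\lambda\geq0$ define $x,y\geq0$ and $R$ by
$$
\lambda x^2+\tfrac23x^3=\rho^2=\tfrac23y^3\,,\qquad R=x+\lambda\,.
$$
Then $x'xR=\rho^2$, $\frac23x\leq x'\leq x$ and $x\leq y\leq x+\lambda/2$. The metrics of Candelas and de la Ossa, and the corresponding $(2,2)$-forms, are
$$
\eta_\lambda=x'\alpha_0+R\,\alpha_1+x\,\alpha_2\,,\qquad u_\lambda=\tfrac12\eta_\lambda^2=\Phi[\tfrac12x^2,\tfrac12x^2+\lambda x]\,.
$$
They are K\"ahler with volume form $\mu$. For $\lambda>0$ the metric $\eta_\lambda$ is smooth on $Y$ and $\int_\Sigma\eta_\lambda=2\pi\lambda$, while $\eta_0=\frac32\ddb y$ is a cone metric on $Y\setminus\Sigma$.

Let $D_\sigma$ be the dilation of the fibres with $D_\sigma^*y=\sigma y$. Then $D_\sigma^*\eta_\lambda=\sigma\eta_{\lambda/\sigma}$, and $x/y$ is a smooth function of $\lambda/y\in[0,1]$. Hence $\eta_\lambda$ has bounded geometry at the scale $R^{1/2}$, uniformly in $\lambda$. We write $v=O(f)$ if $|\nabla^jv|\leq C_jfR^{-j/2}$ for all $j$, with respect to $\eta_\lambda$. By the same scaling, $\partial_\lambda\eta_\lambda=O(1/R)$, and on $\{y\geq\lambda\}$
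\begin{equation}\label{asy}
u_\lambda-u_0=O(\lambda/y)\,,\qquad \partial_\lambda u_\lambda-Z=O(\lambda/y^2)\,,\qquad Z:=\Phi[-\tfrac y2,\tfrac y2]\,.
\end{equation}
Since $d/ds=\frac23y\,\partial_y$, formula \eqref{red} gives, for every function $\phi$ of $y$,
\begin{equation}\label{conelin}
2E(u_0,\Phi[-\phi,\phi])=\Phi[-\tfrac23y\phi_{yy},\tfrac23y\phi_{yy}]\,.
\end{equation}

The singular time will be $t=0$. From now on
$$
\tau=-t>0\,,\qquad \lambda=\tau^k\,,\qquad h=\tau+R\,,\qquad \ell=1+\log(h/R)\,.
$$

\begin{lemma}\label{approx}
Let $U$ be a neighbourhood of $\Sigma$ in $M$. There is a smooth family $\hat u(t)$ of closed positive $(2,2)$-forms in the class $[\chi^2/2]$, defined for small $\tau>0$, such that:
\begin{enumerate}[(i)]
\item $\hat u=\chi^2/2$ outside $U$, and $\hat u$ is smooth and positive up to $t=0$ on $M\setminus\Sigma$;
\item a neighbourhood of $\Sigma$ in $(M,\Omega)$ is isomorphic to $\{y\leq y_1\}\subset(Y,\Omega_Y)$, and there
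$$
\hat u-u_\lambda=O(h^{k-1})\,,\qquad \mathcal E:=E(\hat u)-\partial_t\hat u=O(h^{2k-1}R^{-2})\,.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
By Grauert's theorem \cite{Gr} (see also \cite{FLY}), $\Sigma$ has a neighbourhood biholomorphic to a disc bundle in $Y$. Write $\Omega=F\Omega_Y$ there and put $G(P)=2\int_0^1F(rP)\,r\,dr$. The function $G$ is a nonzero constant on $\Sigma$, and $P\mapsto G(P)^{1/2}P$ pulls $\Omega_Y$ back to $(G+\frac12\sum w_i\partial_{w_i}G)\Omega_Y=F\Omega_Y$. So we may assume $\Omega=\Omega_Y$ on a disc bundle $U'\subset U$.

Since $H^1(U',\mathcal O)=0$ and $\alpha_1$ generates $H^2(U',\R)$, we have $\chi=b\alpha_1+\ddb\varphi$ on $U'$ with $b>0$. Let $\xi$ be a cut-off function in $U'$ equal to $1$ near $\Sigma$. Replace $\varphi$ by a regularized maximum of $\varphi+\epsilon\xi\log\rho$ and $\rho-K$, with $\epsilon$ small and then $K$ large. This gives a K\"ahler metric $\chi'\in[\chi]$, equal to $\chi$ outside $U$ and to $b\alpha_1+\ddb\rho$ on some set $\{y\leq2y_2\}$. On this set $\frac12\chi'^2=\Phi[\frac12\rho^2,b\rho+\frac12\rho^2]$.

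Now let
$$
\phi=\frac12\sum_{j=1}^k\binom kj\frac{(-3/2)^j}{(j+1)!}\,\tau^{k-j}y^{j+1}\,,\qquad W_0=\Phi[-\phi,\phi]\,.
$$
Comparing coefficients we get $\partial_t(\frac12\lambda y+\phi)=\frac23y\phi_{yy}$. By \eqref{conelin} this means
\begin{equation}\label{mode}
2E(u_0,W_0)=\partial_tW_0+\dot\lambda Z\,.
\end{equation}
Fix a smooth $\zeta\colon\R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Put $W=\Phi[-\zeta(y/\lambda)\phi,\zeta(y/\lambda)\phi]$. Then $W=O(h^{k-1})$, so the form
$$
u_\lambda+W=\Phi[n_1,n_2]\,,\quad n_1=\tfrac12x^2-\zeta(y/\lambda)\phi\,,\quad n_2=\tfrac12x^2+\lambda x+\zeta(y/\lambda)\phi\,,
$$
lies between $\frac12u_\lambda$ and $2u_\lambda$ on $\{y\leq2y_1\}$ if $y_1$ and $\tau$ are small. Its error is
$$
\mathcal E=2E(u_\lambda,W)+E(W)-\dot\lambda\,\partial_\lambda u_\lambda-\partial_tW\,.
$$
For $y\leq2\lambda$ each term is $O(\tau^{k-1}/\lambda)=O(h^{2k-1}R^{-2})$. For $y\geq2\lambda$, \eqref{mode} gives
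$$
\mathcal E=2E(u_\lambda-u_0,W_0)+E(W_0)-\dot\lambda(\partial_\lambda u_\lambda-Z)\,.
$$
By \eqref{asy} this is $O(\lambda h^{k-1}y^{-2})+O(h^{2k-2}y^{-1})=O(h^{2k-1}R^{-2})$.

It remains to glue. At $t=0$ we have $n_i=\frac12y^2\pm{\rm const}\cdot y^{k+1}$. For small $y_1<y_2/2$ we can therefore choose functions $m_1^*,m_2^*$ with positive derivatives which equal $n_1|_{t=0},n_2|_{t=0}$ for $y\leq2y_1$ and $\frac12\rho^2,\,b\rho+\frac12\rho^2$ for $y\geq y_2$. Put
$$
\hat m_i=(1-\zeta(y/y_1))\,n_i+\zeta(y/y_1)\,m_i^*\,.
$$
Let $\hat u=\Phi[\hat m_1,\hat m_2]$ on $\{y\leq2y_2\}$ and $\hat u=\frac12\chi'^2$ elsewhere. For $y\geq y_1$ we have $\hat m_i\to m_i^*$ smoothly as $t\to0$, so $\hat u$ is positive for small $\tau$. Finally, $\hat u-\frac12\chi'^2$ has a smooth primitive supported in $\{y\leq y_2\}$.
\end{proof}

The next lemma is proved by the method of Donnelly and Fefferman \cite{DF}. We write $\Q(V)=\int\langle\square V,V\rangle=\frac12\int(|dV|^2+|d^*V|^2)$.

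\begin{lemma}\label{hardy}
Let $\tau>0$ and let $\lambda\in[0,\tau/2]$ be arbitrary. Every compactly supported real $(2,2)$-form $V$ on $(Y,\eta_\lambda)$, or on $Y\setminus\Sigma$ if $\lambda=0$, satisfies
$$
\int\ell^{-2}\Big(|\nabla V|^2+\frac{|V|^2}R\Big)\leq C\,\Q(V)+C\int\frac{|V|^2}h
$$
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Suppose first that $V$ is supported in $\{R\leq2\tau\}$. There $q=1/\log(2e\tau/R)$ is at most $1$ and is comparable to $\ell^{-1}$. Let $\psi$ be a function of $s$ with $\psi'=xq/R$; for $\lambda>0$ it is smooth across $\Sigma$. The eigenvalues of $\Theta=\ddb\psi$ with respect to $\eta_\lambda$ are
$$
\gamma_0=\frac{\lambda q+xq^2}{R^2}\,,\qquad\gamma_1=\frac{xq}{R^2}\,,\qquad\gamma_2=\frac{(x+\lambda)q}{R^2}\,.
$$
On $(2,2)$-forms the eigenvalues of $[\Theta\wedge\cdot\,,\Lambda]$ are the numbers $\gamma_a$ and $\gamma_a+\gamma_b-\gamma_c$, with $\{a,b,c\}=\{0,1,2\}$. All of them are at least $xq^2/R^2$. Also $|\partial\psi|^2=\psi'^2/x'\leq\frac32xq^2/R^2$.

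Write $\Theta\wedge\beta=d(d^c\psi\wedge\beta)+d^c\psi\wedge d\beta$ for $\beta=\Lambda V$ and for $\beta=V$, and integrate by parts. By the K\"ahler identities, $|d\Lambda V|$ and $|d^*(\eta_\lambda\wedge V)|$ are at most $C(|dV|+|d^*V|)$. Hence
\begin{align*}
\int\frac{xq^2}{R^2}|V|^2&\leq\int\langle\Theta\wedge\Lambda V,V\rangle-\langle\Theta\wedge V,\eta_\lambda\wedge V\rangle\\
&\leq C\int|d\psi||V|(|dV|+|d^*V|)\,.
\end{align*}
By the Cauchy-Schwarz inequality, $\int xq^2R^{-2}|V|^2\leq C\Q(V)$.

For $x\geq\lambda$ we have $x/R\geq\frac12$. For the remaining region, G\aa rding's inequality and Rellich's theorem on $(Y,\eta_1)$ give, after scaling,
$$
\int_{x\leq\lambda}\frac{|V|^2}\lambda\leq C\int_{x\leq2\lambda}\Big(|dV|^2+|d^*V|^2+\frac x{\lambda^2}|V|^2\Big)\,.
$$
On $\{x\leq2\lambda\}$ the function $q\leq 1$ varies by a bounded factor. Thus $\int|V|^2/(R\ell^2)\leq C\Q(V)$.

For general $V$ we apply this to $(1-\zeta(R/\tau))V$ and use $1/R\leq2/h$ on $\{R\geq\tau\}$. This bounds $\int|V|^2/(R\ell^2)$. The gradient term is then bounded by the Weitzenb\"ock formula for $V/\ell$, since $|{\rm Rm}|+|\nabla\ell|^2\leq C/R$.
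\end{proof}

Choose Hermitian metrics $g(t)$ on $M$ with volume form $\mu$, equal to $\eta_\lambda$ on $\{y\leq y_1\}$, and extend $R$ from this set to a positive function on $M$. We make both choices smooth and positive up to $t=0$ on $M\setminus\Sigma$. Norms now refer to $g(t)$. We have
\begin{equation}\label{scales}
\begin{gathered}
ch^k\leq R\leq h\leq C\,,\qquad|\nabla R|^2\leq CR\,,\\
|\partial_tR|\leq C\,,\qquad|\partial_tg|\leq Ch/R\,.
\end{gathered}
\end{equation}
In particular $\ell\leq C(1+|\log h|)$. Let $\V$ be the space of $d$-exact real $(2,2)$-forms of class $L^2$ on $M$, and put
$$
L=2E(\hat u,\cdot)\,,\qquad A=4k-\tfrac32\,,\qquad B=A+\tfrac14\,.
$$
The operator $L$ takes values in exact forms, and on closed forms its principal part is $\Delta_{\hat u}$. By Lions' theorem, the Cauchy problem for $\partial_tv=Lv+f$ is thus well posed in $\V$ on compact intervals of negative times.

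\begin{lemma}\label{inverse}
There are $\tau_*>0$ and a linear map $\mathcal G$ which assigns to every $f\colon(-\tau_*,0)\to\V$ with $\mathbf F^2:=\iint|f|^2Rh^{-B}<\infty$ a $\V$-valued solution $v=\mathcal Gf$ of $\partial_tv=Lv+f$ such that
$$
\iint|v|^2R^{-1}h^{-A}\leq C\,\mathbf F^2\,.
$$
\end{lemma}

\begin{proof}
Put
$$
\|v\|_t^2=\int_M|v|^2h^{-B}\,,\qquad\mathcal D_t(v)=\int_M\Big(|d^*v|^2+\frac{|v|^2}{R\ell^2}\Big)h^{-B}\,.
$$

{\bf Claim 1.} {\em For small $\tau$, every $\V$-valued solution of $\partial_tv=Lv+f$ satisfies}
\begin{equation}\label{energy}
\frac d{dt}\|v\|_t^2+c\,\mathcal D_t(v)\leq C_0\int|v|^2h^{-B-1}+C\int|f|^2R\ell^2h^{-B}\,.
\end{equation}

Write $h^{-B}=\xi_1^2+\xi_2^2$, where $h^{B/2}\xi_1$ and $h^{B/2}\xi_2$ are time-independent cut-off functions supported in $\{y<2\epsilon\}$ and in $M\setminus\{y\leq\epsilon\}$. By \eqref{scales}, $|\nabla\xi_i|^2+|\partial_th^{-B}|\leq C_\epsilon h^{-B-1}$. Let $V=\xi_1v$ and $I=\int|v|^2h^{-B-1}$.

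On the support of $\xi_1$ the form $\mu$ is parallel, so \eqref{lin} and \eqref{local} give $Lv=-\square v+\nabla^2(W*v)$, with $W=\hat u-u_\lambda=O(h)$. Integrating by parts,
$$
\int\xi_1^2\big(2\langle Lv,v\rangle+C|\partial_tg||v|^2\big)\leq-2\Q(V)+C\int h\Big(|\nabla V|^2+\frac{|V|^2}R\Big)+C_\epsilon I\,,
$$
where $C$ does not depend on $\epsilon$. If $\epsilon$ and $\tau$ are small, so is $h\ell^2$ on the support of $V$. By Lemma \ref{hardy} the right-hand side is then at most
$$
-\Q(V)-c\int\frac{|V|^2}{R\ell^2}+C_\epsilon I\,.
$$
Fix such an $\epsilon$. On the support of $\xi_2$ all coefficients are smooth up to $t=0$, and the corresponding integral is at most $-c\int\xi_2^2|\nabla v|^2+CI$. We add the two estimates and use $2|f||v|\leq c'|v|^2/(R\ell^2)+|f|^2R\ell^2/c'$ with $c'$ small. This proves Claim 1.

\medskip
Next we consider the cone $(Y\setminus\Sigma,\eta_0)$. Let $\mathcal H$ be the space of real $(2,2)$-forms in $L^2(e^{-3y/2}\mu)$, and put
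$$
\beta=\tfrac12(B-3)\,,\qquad T_\sigma=\sigma^{-2-\beta}D_\sigma^*\,,\qquad\mathcal A=\square+\nabla_{y\partial_y}-\beta\,.
$$
If $\partial_tV=-\square V$ on the cone, then $\tilde V(\varsigma)=T_\tau V(-\tau)$, with $\tau=e^{-\varsigma}$, solves $\partial_\varsigma\tilde V=-\mathcal A\tilde V$. Since $|\partial y|^2=\frac23y$ and $\square y=-2$, we have
$$
e^{-3y/4}\mathcal A\,e^{3y/4}=\square+\tfrac38y-\tfrac32-\beta\,.
$$
So $\mathcal A$ is symmetric and bounded below on compactly supported forms in $\mathcal H$, and we take its Friedrichs extension.

\medskip
{\bf Claim 2.} {\em $\mathcal A$ has compact resolvent. Its form domain contains every closed $V$ for which $\|V\|_{-1}$ and $\mathcal D_{-1}(V)$, computed on the cone with $R=y$, are finite.}

\medskip
Consider a bounded set in the form domain. Its $\mathcal H$-mass is uniformly small near the vertex by Lemma \ref{hardy}, because $y\ell^2\to0$ there, and near infinity because of the potential $\frac38y$. Rellich's theorem gives compactness.

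For the second assertion, cutting off at infinity is harmless because of the Gaussian weight. Near the vertex we multiply $V$ by $1-\zeta(\ell/j)$. The gradient of this function contributes at most $C\int_{\ell\geq j}|V|^2/(y\ell^2)$ to the quadratic form, and this tends to $0$ as $j\to\infty$. Claim 2 follows.

\medskip
Let $\kappa_1,\dots,\kappa_d$ be the negative eigenvalues of $\mathcal A$, with orthonormal eigenforms $\varphi_1,\dots,\varphi_d$. Fix $\nu\in(0,\frac1{16})$ with $\kappa_i\leq-3\nu$ for all $i$. For a small $\theta\in(0,1)$, to be chosen, let $t_j=-\theta^j$ and $\|\cdot\|_j=\|\cdot\|_{t_j}$. Let $S_j\colon\V\to\V$ be $\theta^{2\nu}$ times the solution operator of $\partial_tv=Lv$ from $t_j$ to $t_{j+1}$. With $\sigma=\theta^j$, define
$$
(p_jv)_i=\int_{\sigma\leq y\leq y_1/\sigma}\langle T_\sigma v,\varphi_i\rangle_{\eta_0}\,e^{-3y/2}\,,\qquad N={\rm diag}(\theta^{\kappa_i+2\nu})\,.
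$$

{\bf Claim 3.} {\em For small $\theta$ these data satisfy the assumptions of Theorem $\ref{rec}$.}

\medskip
We have $|Nz|\geq\theta^{-\nu}|z|\geq2|z|$ for small $\theta$. The rescaling $v(t)\mapsto T_\sigma v(\sigma t)$ preserves $\|v\|_t$ and $\mathcal D_t(v)\,dt$ on the model region, provided that $\lambda$ is replaced by $\sigma^{k-1}\tau^k$. Since $\eta_{\sigma^{k-1}}$ and $\eta_0$ are uniformly equivalent on $\{y\geq\sigma\}$, assumption (i) follows from the Cauchy-Schwarz inequality.

Take any sequence $j\to\infty$ and solutions $v_j$ of $\partial_tv=Lv$ with $\|v_j(t_j)\|_j\leq1$. Let $V_j(t)=T_\sigma v_j(\sigma t)$ for $t\in[-1,-\theta]$. By \eqref{energy} and $h\geq\tau$, the rescaled norms and the time integrals of the rescaled $\mathcal D_t$ are bounded. On compact subsets of the cone the rescaled forms $\sigma^{-2}D_\sigma^*\hat u$ converge smoothly to $u_0$. By interior estimates and \eqref{lin}, a subsequence of $V_j$ converges to a closed solution $V$ of $\partial_tV=-\square V$. The convergence is strong in $L^2_{\rm loc}$ of space-time. It is also weak in $L^2_{\rm loc}$ at each time in $[-1,-\theta]$, because the equation makes $V_j(t)$ equicontinuous as distributions.

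By Claim 2, $\tilde V$ is square integrable in time with values in the form domain. Hence $\tilde V(\varsigma)=e^{-\varsigma\mathcal A}V(-1)$. By weak convergence,
$$
(p_jv_j(t_j))_i\to\langle V(-1),\varphi_i\rangle_{\mathcal H}\,,\qquad(p_{j+1}v_j(t_{j+1}))_i\to\theta^{\kappa_i}\langle V(-1),\varphi_i\rangle_{\mathcal H}\,.
$$
As the sequence was arbitrary, this proves (ii).

Suppose in addition that $p_jv_j(t_j)\to0$. Then $V(-1)$ is orthogonal to all $\varphi_i$, so $\|\tilde V(\varsigma)\|_{\mathcal H}\leq\|V(-1)\|_{\mathcal H}\leq C$. It follows that
$$
\int_{y\leq C_0\tau/\nu}|V(t)|^2(\tau+y)^{-B}\leq C_1\,,
$$
with $C_1$ independent of $\theta$. We split the right-hand side of \eqref{energy} according to whether $h\leq C_0\tau/\nu$. In rescaled variables this gives
$$
\frac d{dt}\big(\tau^\nu\|v_j(\sigma t)\|^2_{\sigma t}\big)\leq C_0\,\tau^{\nu-1}\int_{h\leq C_0\tau/\nu}|V_j|^2h^{-B}\,.
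$$
We may integrate in $t$ and pass to the limit, since the bound on $\iint|V_j|^2/(R\ell^2)$ excludes concentration at the vertex. We obtain $\limsup\|v_j(t_{j+1})\|^2_{j+1}\leq(1+C_0C_1/\nu)\theta^{-\nu}$. Thus, fixing $\theta$ small enough,
$$
\limsup\|S_jv_j(t_j)\|_{j+1}\leq(1+C_0C_1/\nu)^{1/2}\theta^{3\nu/2}\leq\tfrac14\,.
$$
Consequently there is $\epsilon>0$ such that, for large $j$, $|p_jv|\leq\epsilon\|v\|_j$ implies $\|S_jv\|_{j+1}\leq\frac12\|v\|_j$. For all other $v$, \eqref{energy} gives $\|S_jv\|_{j+1}\leq C\|v\|_j\leq C\epsilon^{-1}|p_jv|$. This proves (iii) and Claim 3.

\medskip
Let $j_0$ be given by Theorem \ref{rec} and put $\tau_*=\theta^{j_0}$. Let $f_j$ be the value at $t_{j+1}$ of the solution of $\partial_tv=Lv+f$ which vanishes at $t_j$. Since $\ell\leq Cj$ on $[t_j,t_{j+1}]$, \eqref{energy} gives $\|f_j\|_{j+1}\leq Cj\,\mathbf F$. We apply Theorem \ref{rec} to the bounded sequence $\theta^{2\nu(j+1)}f_j$, with unknowns $\theta^{2\nu j}v(t_j)$. This yields a solution $v$, linear in $f$, with $\|v(t_j)\|_j\leq C\theta^{-2\nu j}\mathbf F$. By \eqref{energy} again,
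$$
\sup_{[t_j,t_{j+1}]}\|v\|_t^2+\int_{t_j}^{t_{j+1}}\mathcal D_t(v)\,dt\leq C\theta^{-4\nu j}\,\mathbf F^2\,.
$$
Now $h^{-A}=h^{1/4}h^{-B}$. Moreover $h^{1/4}/R$ is at most $C\tau^{1/4}/R$ for $R\leq\tau$, and at most $C\tau^{-3/4}$ for $R\geq\tau$. Therefore
$$
\int_{t_j}^{t_{j+1}}\!\!\int_M|v|^2R^{-1}h^{-A}\leq Cj^2\theta^{(1/4-4\nu)j}\,\mathbf F^2\,.
$$
The sum over $j$ converges because $\nu<\frac1{16}$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
For $(P,t)\in M\times[-\tau_*/2,0)$ consider the cylinder
$$
Q=B_{g(t)}(P,r)\times\big((t-r^2,t+r^2)\cap(-\infty,0)\big)\,,\qquad r=\epsilon R(P,t)^{1/2}\,,
$$
and let $2Q$ be the cylinder with $2r$ in place of $r$. Fix $\epsilon$ small. By \eqref{scales}, $R$, $h$ and $g$ vary by bounded factors on $2Q$, and the volume of $Q$ is comparable to $R^4$. By Vitali's argument we can choose countably many such cylinders which cover $M\times[-\tau_*/2,0)$, so that each $2Q$ meets a bounded number of the other doubled cylinders. Let $R_Q,h_Q$ be the values of $R,h$ at the centre of $Q$.

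Using the normalized measure on $Q$, define
\begin{gather*}
a_Q(v)=\big\||v|+R^{1/2}|\nabla v|+R|\nabla^2v|+R|\partial_tv|\big\|_{L^9(Q)}\,,\qquad b_Q(f)=\|Rf\|_{L^9(Q)}\,,\\
\|v\|_{\mathcal X}^2=\sum_QR_Q^3h_Q^{-A}a_Q(v)^2\,,\qquad\|f\|_{\mathcal Y}^2=\sum_QR_Q^3h_Q^{-B}b_Q(f)^2\,.
\end{gather*}
Let $\mathcal Y$ be the Banach space of $\V$-valued $f$ which vanish for $t<-\tau_*/2$ and have finite norm. We need three estimates.

First, $\iint|f|^2Rh^{-B}\leq C\|f\|^2_{\mathcal Y}$ by H\"older's inequality. The form $v=\mathcal Gf$ is closed, so it solves a parabolic system with principal part $\Delta_{\hat u}$. At the scale $R^{1/2}$ the coefficients are bounded with all their spatial derivatives, and uniformly continuous in time. The interior $L^p$ estimate gives
$$
a_Q(v)\leq C\big(\|v\|_{L^2(2Q)}+\|Rf\|_{L^9(2Q)}\big)\,,
$$
again with normalized measures. Summing and using Lemma \ref{inverse}, we get
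\begin{equation}\label{G}
\|\mathcal Gf\|_{\mathcal X}\leq C\|f\|_{\mathcal Y}\,.
\end{equation}

Second, $9$ exceeds the parabolic dimension $8$, so the Sobolev embedding applies. Since $R\geq ch^k$ and $A-3k\geq\frac12$,
\begin{equation}\label{sup}
\sup_Q(|v|+R^{1/2}|\nabla v|)\leq Ca_Q(v)\leq CR_Q^{-3/2}h_Q^{A/2}\|v\|_{\mathcal X}\leq Ch_Q^{1/4}\|v\|_{\mathcal X}\,.
\end{equation}
By \eqref{local} we have $b_Q(E(v,w))\leq Ca_Q(v)a_Q(w)$. As $B-A\leq\frac12$, \eqref{sup} yields
\begin{equation}\label{bil}
\|E(v,w)\|_{\mathcal Y}\leq C\|v\|_{\mathcal X}\|w\|_{\mathcal X}\,.
\end{equation}

Third, $\mathcal E$ is exact because the class of $\hat u$ is constant. Since $4k-2-B=-\frac34$ and $\int_MR^{-3}\leq C|\log\tau|$, Lemma \ref{approx} gives
$$
\|\mathcal E\|^2_{\mathcal Y}\leq C\iint h^{-3/4}R^{-3}\leq C\int_0^{\tau_*}\tau^{-3/4}|\log\tau|\,d\tau<\infty\,.
$$
Let $\mathbf 1_{t'}$ be the characteristic function of $(t',0)$. By dominated convergence, $\|\mathbf 1_{t'}\mathcal E\|_{\mathcal Y}\to0$ as $t'\to0$.

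By \eqref{G} and \eqref{bil}, for $t'$ close to $0$ the map
$$
f\mapsto\mathbf 1_{t'}\big(\mathcal E+E(\mathcal Gf)\big)
$$
is a contraction of the closed ball of radius $2\|\mathbf 1_{t'}\mathcal E\|_{\mathcal Y}$ in $\mathcal Y$. Let $f$ be its fixed point, $v=\mathcal Gf$ and $u=\hat u+v$. On $(t',0)$ we have
$$
\partial_tu=E(\hat u)+2E(\hat u,v)+E(v)=E(u)\,.
$$
The form $u$ is closed and lies in $[\chi^2/2]$. By \eqref{sup}, $|v|\leq o(1)h^{1/4}$, where $o(1)\to0$ as $t'\to0$. Hence $u$ is positive and, as a tensor, uniformly equivalent to $g^{-1}$. Parabolic regularity for \eqref{par} shows that $u$ is smooth on $M\times(t',0)$, and up to $t=0$ on $M\setminus\Sigma$.

Let $\omega(t)$ be the corresponding metrics and let $\omega_0=\omega(t'/2)$. Since $g$ has volume form $\mu$, the function $|\Omega|_\omega$ stays between two positive constants. Along $\Sigma$ we have $\hat u=u_\lambda$ and $h\to0$, so
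$$
\tau^{-k}\int_\Sigma\omega(t)\to2\pi\quad\mbox{as }t\to0\,.
$$
By uniqueness $\omega(t)$ is, up to an affine change of time, the solution of \eqref{AF} starting from $\omega_0$. It cannot be extended to $t=0$, because the area of $\Sigma$ tends to zero.

It remains to estimate the $L^1$-norm with respect to $\chi$. Outside $U$ we have $u-\frac12\chi^2=v$, which tends to $0$ uniformly as $t'\to0$. Since $u\in[\chi^2/2]$,
$$
\int_Uu\wedge\chi=\frac12\int_U\chi^3-\int_{M\setminus U}v\wedge\chi\,.
$$
As $u$ is positive, the left-hand side controls $\|u\|_{L^1(U)}$. So $\|2u-\chi^2\|_{L^1}<\delta$ if we choose first $U$ and then $|t'|$ small enough.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{alln}$]
Let $u(t)$ be the solution constructed above on a general quintic threefold, with $\chi$ Ricci-flat and $\mu=\chi^3/6$. Take the product with a flat torus $(T,\chi_T)$ of complex dimension $n-3$. By \eqref{local}, the tensor $u(t)\oplus\chi_T^{-1}$ is a closed solution of \eqref{flow}. As a form, it differs from $(\chi+\chi_T)^{n-1}/(n-1)!$ by $(u-\frac12\chi^2)\wedge\chi_T^{n-3}/(n-3)!$, which is exact and small in $L^1$.
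\end{proof}

\begin{rem}{\em The bundle $T\Sigma$ has degree $2$, and curvature decreases in holomorphic subbundles. So in Theorem \ref{main} the Chern curvature satisfies $\sup_\Sigma|{\rm Rm}|\geq c(T-t)^{-k}$. The singularities are therefore of Type II, and the curvature can blow up faster than any prescribed power of $(T-t)^{-1}$.}
\end{rem}

\section{Proof of Theorem \ref{rec}}\label{last}

\begin{proof}
Let $\Gamma_j(\kappa)=\{v\in\V:\|v\|_j\leq\kappa|p_jv|\}$. Fix $\kappa_1\geq4K$ so large that $(2K+4K|N|)/\kappa_1\leq\frac18$. We only consider $j$ so large that (i)--(iii) hold, $\varepsilon_j\kappa_1\leq\frac12$ and $2K\varepsilon_j\leq\frac18$. If $\kappa\leq\kappa_1$ and $v\in\Gamma_j(\kappa)$, then (ii) and (iii) give
\begin{equation}\label{cone}
|p_{j+1}S_jv|\geq\tfrac32|p_jv|\,,\qquad S_jv\in\Gamma_{j+1}\big(\tfrac13(\kappa+2K)\big)\,.
\end{equation}

Let $d_j$ be the largest dimension of a linear subspace contained in $\Gamma_j(\kappa_1)$. On such a subspace $p_j$ is injective, and so is $S_j$ by \eqref{cone}. Hence $d_j\leq d_{j+1}\leq d$, and $d_j$ is eventually constant. Take a subspace of this final dimension and push it forward by the maps $S_j$. The iterates of $\kappa\mapsto\frac13(\kappa+2K)$ tend to $K$. So for all $j$ from some $j_0$ on we obtain subspaces $U_j$ with
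$$
U_j\subset\Gamma_j(2K)\,,\qquad S_jU_j=U_{j+1}\,,\qquad\dim U_j=d_j\,.
$$
Let $W_j=\{w\in\V:p_jw\perp p_jU_j\}$. Then $\V=U_j\oplus W_j$, and the projection $P_j$ onto $W_j$ satisfies
\begin{equation}\label{proj}
\|v-P_jv\|_j\leq2K|p_jv|\leq2K^2\|v\|_j\,.
\end{equation}

\medskip
{\bf Claim.} {\em $\|P_{j+1}S_jw\|_{j+1}\leq\frac34\|w\|_j$ for every $w\in W_j$.}

\medskip
We first show that $|p_jw|\leq2\|w\|_j/\kappa_1$. Otherwise $w\neq0$, and for every $u\in U_j$ orthogonality would give
$$
\|u+w\|_j\leq2K|p_ju|+\tfrac12\kappa_1|p_jw|\leq\kappa_1|p_j(u+w)|\,.
$$
Then $U_j\oplus\R w\subset\Gamma_j(\kappa_1)$, against the definition of $d_j$. Now \eqref{proj}, (ii) and (iii) yield
$$
\|P_{j+1}S_jw\|_{j+1}\leq\Big(\frac12+\frac{2K}{\kappa_1}+2K\Big(\frac{2|N|}{\kappa_1}+\varepsilon_j\Big)\Big)\|w\|_j\leq\frac34\|w\|_j\,,
$$
which is the claim.

\medskip
Given $(f_j)$, let $F=\sup\|f_j\|_{j+1}$ and define
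$$
w_{j_0}=0\,,\qquad w_{j+1}=P_{j+1}(S_jw_j+f_j)\,,\qquad e_j=S_jw_j+f_j-w_{j+1}\in U_{j+1}\,.
$$
By the claim and \eqref{proj}, $\|w_j\|_j+\|e_j\|_{j+1}\leq CF$. On $U_j$ the norms $\|\cdot\|_j$ and $|p_j\cdot|$ are uniformly equivalent. By \eqref{cone}, the inverse of $S_j\colon U_j\to U_{j+1}$ has norm at most $\frac23$ with respect to the latter. Therefore the series
$$
u_j=-\sum_{i\geq j}S_j^{-1}\cdots S_i^{-1}e_i
$$
converges in $U_j$, with $\|u_j\|_j\leq CF$ and $u_{j+1}=S_ju_j+e_j$. The sequence $v_j=u_j+w_j$ depends linearly on $(f_j)$ and has the required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} L. Bedulli and L. Vezzoni, {\em On the stability of the anomaly flow}, arXiv:2005.05670.

\bibitem{CO} P. Candelas and X. de la Ossa, {\em Comments on conifolds}, Nuclear Phys. B {\bf 342} (1990).

\bibitem{DF} H. Donnelly and C. Fefferman, {\em $L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. {\bf 118} (1983).

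\bibitem{FHP} T. Fei, Z. Huang and S. Picard, {\em The Anomaly flow over Riemann surfaces}, arXiv:1711.08186.

\bibitem{FP} T. Fei and D. H. Phong, {\em Unification of the K\"ahler-Ricci and Anomaly flows}, arXiv:1905.02274.

\bibitem{FPPZ} T. Fei, D. H. Phong, S. Picard and X. Zhang, {\em Estimates for a geometric flow for the Type IIB string}, arXiv:2004.14529.

\bibitem{FG} L. Foscolo and M. Garcia-Fernandez, {\em Cohomogeneity one solutions of the IIB system}, arXiv:2609.28280.

\bibitem{FLY} J. Fu, J. Li and S.-T. Yau, {\em Balanced metrics on non-K\"ahler Calabi-Yau threefolds}, J. Differential Geom. {\bf 90} (2012).

\bibitem{GV} M. Gallo and L. Vezzoni, {\em On the Calabi estimate of geometric flows of Hermitian metrics}, arXiv:2604.18195.

\bibitem{Gr} H. Grauert, {\em \"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. {\bf 146} (1962).

\bibitem{Ka} S. Katz, {\em On the finiteness of rational curves on quintic threefolds}, Compositio Math. {\bf 60} (1986).

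\bibitem{Kl} N. Klemyatin, {\em Convergence of Hermitian manifolds and the Type IIB flow}, arXiv:2109.00312.

\bibitem{KL} H. Koch and T. Lamm, {\em Geometric flows with rough initial data}, Asian J. Math. {\bf 16} (2012).

\bibitem{Lu} A. Lunardi, {\em Analytic semigroups and optimal regularity in parabolic problems}, Birkh\"auser, 1995.

\bibitem{PPZ} D. H. Phong, S. Picard and X. Zhang, {\em A flow of conformally balanced metrics with K\"ahler fixed points}, arXiv:1805.01029.

\bibitem{Pi} S. Picard, {\em The Strominger system and flows by the Ricci tensor}, arXiv:2402.17770.

\bibitem{Si} M. Simon, {\em Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. {\bf 10} (2002).

\bibitem{St1} M. Stolarski, {\em Curvature blow-up in doubly-warped product metrics evolving by Ricci flow}, arXiv:1905.00087.

\bibitem{St2} M. Stolarski, {\em Closed Ricci flows with singularities modeled on asymptotically conical shrinkers}, arXiv:2202.03386.

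\bibitem{Str} J. Streets, {\em Pluriclosed flow on K\"ahler manifolds}, arXiv:2611.11614.

\bibitem{Ve} J. J. L. Vel\'azquez, {\em Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. {\bf 21} (1994).

\end{thebibliography}

\end{document}
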